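\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\LL}{\mathsf L}
\newcommand{\Aff}{\mathsf{Aff}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\hmu}{\hat\mu}
\newcommand{\hg}{\hat g}
\newcommand{\hl}{\hat\lambda}

\begin{document}

\title[Volume growth]{Volume growth of complete affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{57S30, 22E40, 53C15}
\keywords{affine manifold, proper action, volume growth, orbit counting,
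Cartan projection, Lorentz metric}

\begin{abstract}
Let $M$ be a complete affine $n$-manifold with parallel volume and completely
reducible linear holonomy. We show that if $\pi_1(M)$ is not virtually
solvable, then the Euclidean ball of radius $R$ covers a part of $M$ of volume
at least $R^{2-\ve}$. Moreover almost every orbit of $\pi_1(M)$ has only
$O(R^{n-1+\ve})$ points in this ball. When the holonomy contains no
translations, we obtain larger exponents from the weights of its Zariski
closure. The dimension is arbitrary, and the group need not be finitely
generated. As an application, the same gap in volume growth holds for all
complete flat Lorentz manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $V$ be a real vector space of dimension $n$. A subgroup
$\G\subset\Aff(V)$ is {\em proper\/} if, for every compact $\Omega\subset V$,
only finitely many $\gamma\in\G$ satisfy
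$\gamma\Omega\cap\Omega\neq\emptyset$. If $\G$ also acts freely, then
\begin{equation*}
M=V/\G
\end{equation*}
is a {\em complete affine manifold.\/} Write
$\gamma(x)=\LL(\gamma)x+u(\gamma)$, where $\LL(\gamma)$ is linear. We call $\G$:
\begin{itemize}
\item {\em unimodular\/} if $|\det\LL(\gamma)|=1$ for all $\gamma\in\G$;
\item {\em reductive\/} if $V$ is a direct sum of irreducible
$\LL(\G)$-modules.
\end{itemize}

Milnor~\cite{Mi} asked whether a proper group must be virtually solvable, and
Margulis~\cite{Ma1} found free groups in dimension three which are not. The
resulting $3$-manifolds are now well understood. Drumm~\cite{Dr} built them
from crooked fundamental polyhedra, and Charette-Drumm-Goldman~\cite{CDG}
showed that this construction gives every example over a three-holed sphere.
For finitely generated groups they are open handlebodies
\cite{ChG,DGK1,ChDG}, and crooked polyhedra exist whenever the linear part is
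convex cocompact~\cite{DGK2}. Many nonsolvable examples exist in higher
dimensions \cite{AMS2,Sm,DGK3}, but nothing like a classification is
available; see the survey~\cite{DDGS}.

All these manifolds are open, and this is expected to be a general phenomenon.

\begin{conj*}[Auslander~\cite{Au}]
If $\G$ is proper and $V/\G$ is compact, then $\G$ is virtually solvable.
\end{conj*}

\noindent
Fried-Goldman~\cite{FG} proved this in dimension three, and
Goldman-Kamishima~\cite{GK} for Lorentz isometries. It also holds when the
simple factors of the Zariski closure have real rank at most one
(see Tomanov~\cite{To}), and in dimension less than seven
(Abels-Margulis-Soifer~\cite{AMS3}).

The three-dimensional examples are much more than noncompact. A crooked
polyhedron as in \cite{CDG} contains an open cone of timelike vectors, apart
from a bounded piece, and so occupies a definite proportion of every large ball. This paper asks
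how large a nonsolvable quotient must be in any dimension, without assuming
that it has a fundamental polyhedron or even finite topological type.

Let $B_R\subset V$ be the closed ball of radius $R$ about $0$ for some
Euclidean norm. If $\G$ is unimodular, Lebesgue measure descends to $M$, and
we define the {\em volume growth function\/}
\begin{equation*}
v(R):=\Vol\big(\text{image of $B_R$ in $M$}\big).
\end{equation*}
For a flat Riemannian manifold this is the volume of a metric ball. Changing
the norm or the origin changes $R$ by at most a bounded factor.

\begin{thmA*}
Let $\G\subset\Aff(V)$ be proper, unimodular and reductive, and suppose that
$\G$ is not virtually solvable. Then for every $\ve>0$:
\begin{itemize}
\item If $\G$ acts freely, then $v(R)\ge R^{2-\ve}$ for all large $R$;
\item For every compact $\Omega\subset V$,
\begin{equation*}
\Vol\big(\G\Omega\cap B_R\big)=O(R^{n-1+\ve});
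\end{equation*}
\item For almost every $x\in V$,
\begin{equation*}
\#\{\gamma\in\G\mid\gamma(x)\in B_R\}=O(R^{n-1+\ve}).
\end{equation*}
\end{itemize}
\end{thmA*}

Thus volume growth of order less than two already forces virtual solvability;
closed manifolds and manifolds of finite volume are the case of order zero.
The last statement concerns typical orbits only, since $\G$ contains a
nonabelian free group. For orbit counting on reductive homogeneous spaces,
where the bounds are exponential, compare Kassel-Kobayashi~\cite{KK}.

Theorem~A follows from a more precise estimate.

\begin{thmB*}
Let $\G\subset\Aff(V)$ be proper, unimodular and reductive. Suppose that $\G$
contains no nontrivial translation and that $\LL(\G)$ is unbounded. Let $\nu$
be the least rank of a nonzero $\R$-diagonalizable element in the Lie algebra
of the Zariski closure of $\LL(\G)$. Then for every $\ve>0$,
\begin{equation*}
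\sum_{\gamma\in\G}\Vol\big(\gamma B_R\cap B_R\big)=O(R^{2n-\nu+\ve}).
\end{equation*}
Consequently the conclusions of Theorem~A hold with the exponents $2$ and
$n-1$ replaced by $\nu$ and $n-\nu/2$.
\end{thmB*}

Unimodularity implies $\nu\ge2$, and $\nu\geq4$ if $\LL(\G)$ preserves a
complex structure. For Smilga's groups~\cite{Sm} acting on
$\mathfrak{sl}(m,\R)$, we have $\nu=2m-2$. For the irreducible representation
of $\mathsf{SL}(2,\R)$ of odd dimension $n\ge3$, we have $\nu=n-1$.

In Lorentzian geometry the hypothesis of reductivity can be dropped.

\begin{cor*}
Let $M$ be a complete flat Lorentz manifold of any dimension. Either
$\pi_1(M)$ is virtually solvable, or $v(R)\ge R^{2-\ve}$ for every $\ve>0$ and
all large $R$.
\end{cor*}

The proof compares two counts. Give $\gamma$ a weight equal to the product of
those singular values of $\LL(\gamma)$ which are less than $1$. Properness bounds the total
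weight of the elements with nearly equal Cartan projections
(\S\ref{sec:clusters}). If too much weight returns to $B_R$, then long products
of the returning elements violate this bound (\S\ref{sec:returns}). The
difficulty is that different products may be equal. We control this by
inserting auxiliary factors which shrink $B_R$ in $\nu$ or more directions.
These factors cost weight, and we make the cost negligible by manufacturing
them from the same construction at a smaller radius.

Several ingredients come from earlier work. The passage from overlaps to volume
is Blichfeldt's principle~\cite{Bl}, and volume estimates were used to exclude
compact quotients by Margulis~\cite{Ma2}. Putting products in general position
with a finite set of corrections is due to Abels-Margulis-Soifer~\cite{AMS1}
and Benoist~\cite{Be}; counting such products follows Quint~\cite{Q}. The
control of translational parts along a product goes back to
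Margulis~\cite{Ma1}. The bound in \S\ref{sec:clusters} is an affine relative of
Ledrappier's inequality between entropy and Lyapunov exponents~\cite{Le}.

We do not prove Auslander's conjecture in general. Reductivity is essential to
Lemma~\ref{lem:generic}, and we do not know how to do without it. Nor do we know
whether the exponent $2$ in Theorem~A can be raised to $3$, the value for the
examples of \cite{CDG}.

\section{Volume and orbit counting}\label{sec:volume}

This section reduces the geometric statements to an estimate for one function.
Let $\G$ be proper and unimodular. For $R\ge1$ set
\begin{align*}
N_R(x)&:=\#\{\gamma\in\G\mid\gamma(x)\in B_R\},\\
J(R)&:=\sum_{\gamma\in\G}\Vol(\gamma B_R\cap B_R)\;=\;\int_{B_R}N_R(x)\,dx.
\end{align*}
For compact $\Omega\subset V$, let $\mathsf m(\Omega)$ be the number of
$\gamma\in\G$ with $\gamma\Omega\cap\Omega\ne\emptyset$. Then
\begin{equation}\label{eq:overlap}
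\text{each point of $V$ lies in $\gamma\Omega$ for at most
$\mathsf m(\Omega)$ elements $\gamma$.}
\end{equation}

\begin{lemma}\label{lem:blichfeldt}
Suppose $J(R)=O(R^{2n-s})$. Then:
\begin{itemize}
\item If $\G$ acts freely, then $v(R)/R^{s}$ is bounded away from zero;
\item $\Vol(\G\Omega\cap B_R)=O(R^{n-s/2})$ for every compact $\Omega$;
\item $N_R(x)=O(R^{n-s/2+\ve})$ for every $\ve>0$ and almost every $x$.
\end{itemize}
\end{lemma}

\begin{proof}
For a free action, $v(R)=\int_{B_R}N_R^{-1}$. The Cauchy-Schwarz inequality gives
$\Vol(B_R)^2\le v(R)J(R)$, which is the first statement. By \eqref{eq:overlap},
\begin{equation*}
\int_\Omega N_R^2=\sum_{\eta\in\G}\sum_{\gamma\in\G}
\Vol(\gamma\Omega\cap B_R\cap\eta B_R)\le\mathsf m(\Omega)J(R).
\end{equation*}
Hence $\sum_\gamma\Vol(\gamma\Omega\cap B_R)=\int_\Omega N_R=O(R^{n-s/2})$,
which gives the second. It follows that the sum of $R^{-(n-s/2+\ve)}N_R$ over
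$R=2,4,8,\dots$ is locally integrable. Since $N_R$ increases with $R$, this
gives the third.
\end{proof}

A bound $J(R)=O(R^a)$ does not depend on the norm. If it holds for a subgroup
$\G'$ of finite index, then it holds for $\G$: write $\G$ as a finite union of
cosets $\G'\gamma_i$, and use $\gamma_iB_R\subset B_{CR}$.

\begin{lemma}\label{lem:translations}
Let $\Lambda\subset\G$ be the subgroup of translations, let $Z$ be its span,
and let $\bar\G$ be the image of $\G$ in $\Aff(V/Z)$. Then $\bar\G$ is proper
and unimodular, and its function $\bar J$ satisfies
\begin{equation*}
J(R)=O\big(R^{2\dim Z}\bar J(R)\big).
\end{equation*}
If $\G$ is reductive and not virtually solvable, then the same is true of $\bar\G$.
\end{lemma}

\begin{proof}
The group $\Lambda$ is a lattice in $Z$ preserved by $\LL(\G)$, so $\bar\G$ is
unimodular. The preimage of a compact subset of $V/Z$ lies in $\Lambda+\Omega$
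for some compact $\Omega$. Therefore $\G/\Lambda$ acts properly on $V/Z$, and in
particular with finite kernel.

A coset of $\Lambda$ meets $B_R$ in $O(R^{\dim Z})$ points. Thus, with the
quotient norm on $V/Z$, we have $N_R(x)=O(R^{\dim Z}\bar N_R(x+Z))$ uniformly in
$x$. Integrating over $B_R$ gives the estimate.

Complete reducibility passes to quotients. If $\bar\G$ is virtually solvable,
then so is its finite extension $\G/\Lambda$, and hence so is $\G$.
\end{proof}

\section{The linear part}\label{sec:linear}

From here until the end of the proof of Theorem~B, the group $\G$ satisfies the
hypotheses of that theorem. The letter $C$ denotes positive constants depending
only on $\G$, which may change from line to line.

Passing to a subgroup of finite index, assume that the Zariski closure
$S\subset\mathsf{GL}(V)$ of $\LL(\G)$ is Zariski connected. It is a noncompact
reductive group. By Mostow~\cite{Mo} we may choose the inner product so that $S$
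is closed under transposition. Let $K\subset S$ be the subgroup of orthogonal
elements. Let $\fa\neq0$ be a maximal abelian space of symmetric elements in the
Lie algebra, and $\fa^+$ a closed Weyl chamber. Let $P$ be the corresponding
minimal parabolic subgroup, and $N^-$ the transpose of its unipotent radical.

Choose an orthonormal basis $e_1,\dots,e_n$ of eigenvectors for $\fa$, with
weights $\chi_1,\dots,\chi_n\in\fa^*$. Set $|a|:=\max_i|\chi_i(a)|$. We use the
following standard facts \cite{BT,Kn}:
\begin{itemize}
\item Every $g\in S$ lies in $K\exp(\mu(g))K$ for a unique $\mu(g)\in\fa^+$, its
{\em Cartan projection\/};
\item $S=KP$;
\item $N^-P$ is Zariski open in $S$, and multiplication
$N^-\times P\to N^-P$ is a homeomorphism;
\item $|\mu(gb)-\mu(g)|\le C\log\max(\|b\|,\|b^{-1}\|)$ for $g,b\in S$
(see \cite{Ka}).
\end{itemize}
The elements of $P$ are triangular in the following sense:
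\begin{equation}\label{eq:triangular}
\text{if $b\in P$ and $b_{ij}\neq0$, then $\chi_i\ge\chi_j$ on $\fa^+$.}
\end{equation}
So for $a\in\fa^+$, the entries of $\exp(-a)b\exp(a)$ are no larger in absolute
value than those of $b$. The same holds for $\exp(a)b\exp(-a)$ when $b\in N^-$.

Since $\G$ is unimodular, $\sum_i\chi_i=0$. Therefore
\begin{equation*}
\ell(a):=\sum_i\max\big(0,-\chi_i(a)\big)=\frac12\sum_i|\chi_i(a)|
\end{equation*}
is a norm on $\fa$. Write $\mu(\gamma)$ for $\mu(\LL(\gamma))$, and define the
{\em weight\/} of an element $\gamma\in\G$ and of a subset $E\subset\G$ by
\begin{equation*}
\omega(\gamma):=e^{-\ell(\mu(\gamma))},\qquad
\omega(E):=\sum_{\gamma\in E}\omega(\gamma).
\end{equation*}
The ellipsoid $\LL(\gamma)B_1$ has semiaxes $e^{\chi_i(\mu(\gamma))}$. Working
in its principal axes,
\begin{align}
\Vol(\gamma B_R\cap B_R)&\le(2R)^n\,\omega(\gamma),\label{eq:upper}\\
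\Vol(\LL(\gamma)B_1\cap B_1)&\ge\Vol(B_1)\,\omega(\gamma).\label{eq:lower}
\end{align}

Let $V_S$ be the space of vectors fixed by $S$, and let $f(\gamma)$ be the
orthogonal projection of $u(\gamma)$ to $V_S$. The orthogonal complement of
$V_S$ is $S$-invariant, so $f$ is a homomorphism. Since $\fa$ annihilates $V_S$,
\begin{equation}\label{eq:fixed}
\dim V_S\le n-\nu.
\end{equation}

\begin{lemma}\label{lem:discrete}
A compact subset of $S\times V_S$ contains $(\LL(\gamma),f(\gamma))$ for only
finitely many $\gamma\in\G$.
\end{lemma}

\noindent
This follows from a theorem of Auslander; the Appendix gives the details.

Set $\hmu(\gamma):=(\mu(\gamma),f(\gamma))$, and give $\fa\times V_S$ the maximum
of the two norms.

\begin{defn}
A {\em cluster\/} is a nonempty set $W\subset\G$ such that $\hmu(W)$ has
diameter at most $1$.
\end{defn}

\noindent
Clusters are finite, by Lemma~\ref{lem:discrete}.

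\section{Products in general position}\label{sec:words}

We now arrange that all the factors of a product are triangular in suitable
orthonormal frames. Fix a set $K_0\subset K$ of representatives for
$K/(K\cap P)$, containing $1$. Each element of $S$ lies in $kP$ for exactly one
$k\in K_0$.

\begin{lemma}\label{lem:generic}
There exist a finite set $F\subset\G$ and a constant $C_0\ge1$ with the
following property. For all $g\in S$ and $k\in K$ there are $\beta\in F$,
$k'\in K_0$ and $b\in P$ such that
\begin{equation*}
g\,\LL(\beta)\,k=k'\exp(\mu(g))\,b,\qquad\|b^{\pm1}\|\le C_0.
\end{equation*}
\end{lemma}

\begin{proof}
Write $g=k_1\exp(a)k_2$ with $a=\mu(g)$. By Zariski density, some $\beta\in\G$
satisfies $k_2\LL(\beta)k=qp$ with $q\in N^-$ and $p\in P$. This is an open
condition on $(k_2,k)\in K\times K$. By compactness, finitely many $\beta$
suffice, with $q$ and $p$ in fixed compact sets.

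The element $k_1\exp(a)q\exp(-a)$ and its inverse are bounded. Write it as
$k'p'$ with $k'\in K_0$ and $p'\in P$. Then $b:=\exp(-a)p'\exp(a)\,p$ has the
required properties, by \eqref{eq:triangular}.
\end{proof}

Fix one such choice for each pair $(g,k)$. Given a sequence
$\gamma_1,\dots,\gamma_m\in\G$, put $k_m:=1$ and $a_j:=\mu(\gamma_j)$. Working from right to
left, the lemma produces $\beta_j\in F$, $k_{j-1}\in K_0$ and $b_j\in P$ with
\begin{equation*}
\LL(\gamma_j\beta_j)\,k_j=k_{j-1}\exp(a_j)\,b_j.
\end{equation*}
Call $g_j:=\gamma_j\beta_j$ the $j$-th {\em letter,\/} and
\begin{equation*}
w:=g_1\cdots g_m\in\G
\end{equation*}
the {\em word\/} of the sequence. Observe that:
\begin{itemize}
\item $g_{j+1}\cdots g_m$ is the word of $\gamma_{j+1},\dots,\gamma_m$;
\item $\LL(w)\in k_0P$, so the group element $w$ determines $k_0$.
\end{itemize}
In the frames $k_j$ the letters become the affine maps
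$\hg_j:=k_{j-1}^{-1}g_jk_j$, which have the form
\begin{equation*}
\hg_j(x)=\exp(a_j)\,b_j\,x+u_j.
\end{equation*}
Move all the exponentials to the left and use \eqref{eq:triangular}. For a
product of $r$ consecutive letters this gives
\begin{equation}\label{eq:product}
\LL(\hg_{p+1}\cdots\hg_{p+r})=\exp(a_{p+1}+\dots+a_{p+r})\,b,
\qquad b\in P,\quad\|b^{\pm1}\|\le C^r.
\end{equation}
Consequently:
\begin{align}
\Big|\hmu(g_{p+1}\cdots g_{p+r})-\sum_{j=p+1}^{p+r}\hmu(\gamma_j)\Big|
&\le Cr,\label{eq:additive}\\
\omega(w)&\ge C^{-m}\,\omega(\gamma_1)\cdots\omega(\gamma_m).\label{eq:weight}
\end{align}

The first letter of a word is nearly determined by its value of $\hmu$.

\begin{lemma}\label{lem:first}
Fix $w\in\G$ and a ball of radius $\rho\ge1$ in $\fa\times V_S$. Among all
sequences with word $w$ and with $\hmu(\gamma_1)$ in this ball, the pair
$(\gamma_1,\beta_1)$ takes at most $C\rho^C$ values.
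\end{lemma}

\begin{proof}
Covering by unit balls, assume $\rho=1$. Two such sequences have the same
$k_0$. So their first letters satisfy
\begin{equation*}
\LL(g_1^{-1}g_1')=k_1b_1^{-1}\exp(a_1'-a_1)\,b_1'\,(k_1')^{-1},
\end{equation*}
which lies in a fixed compact subset of $S$. Also $f(g_1^{-1}g_1')$ is bounded.
By Lemma~\ref{lem:discrete}, $g_1^{-1}g_1'$ lies in a fixed finite set, and so
does $\beta_1$.
\end{proof}

Next we follow points through a product. Let $I^+\subset\{1,\dots,n\}$ be such
that the span $V^+$ of the $e_i$ with $i\in I^+$ is $P$-invariant. A {\em
trajectory\/} is a sequence of points with $x_{j-1}=\hg_j(x_j)$. Decompose
\begin{equation*}
x_j=x_j^++y_j,\qquad x_j^+\in V^+,\quad y_j\perp V^+.
\end{equation*}
Since $V^+$ is invariant, $y_j$ determines $y_{j-1}$. Furthermore, for any given
$y_r$, there is a unique trajectory $x_r,\dots,x_0$ with $x_0^+=0$. Solving the
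equation $x_{j-1}=\hg_j(x_j)$ for $x_j^+$ gives
\begin{equation}\label{eq:backward}
|x_j^+|\le C_0\,|\exp(-a_j)x_{j-1}^+|+C_0\,|\exp(-a_j)u_j^+|+C_0^2\,|y_j|.
\end{equation}

\begin{lemma}\label{lem:run}
Let $h^+,h^0\ge0$, and suppose that
\begin{equation*}
\theta:=C_0e^{-h^+},\qquad\Theta:=2C_0e^{h^0}
\end{equation*}
satisfy $\theta\Theta\le1/2$. Suppose $|y_q|\le U$, and that for $p<j\le q$:
\begin{itemize}
\item $\chi_i(a_j)\ge h^+$ for $i\in I^+$, and $\chi_i(a_j)\le h^0$ for
$i\notin I^+$;
\item $|u_j|\le U$.
\end{itemize}
Then $|y_j|\le U\Theta^{q-j}$ for $p\le j\le q$, and
\begin{equation*}
|x_q^+|\le\theta^{q-p}|x_p^+|+4C_0^2U.
\end{equation*}
\end{lemma}

\begin{proof}
We have $|y_{j-1}|\le\frac12\Theta|y_j|+U$ and $\Theta\ge2$, which gives the
first inequality by downward induction. Now \eqref{eq:backward} yields
\begin{equation*}
|x_j^+|\le\theta|x_{j-1}^+|+2C_0^2U\Theta^{q-j}.
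\end{equation*}
Iterate, and sum the geometric series in $\theta\Theta$.
\end{proof}

\section{The weight of a cluster}\label{sec:clusters}

The translates of a ball under a proper group overlap boundedly. This limits
the number of elements with a given Cartan projection.

\begin{prop}\label{prop:cluster}
Every cluster $W$ satisfies $\omega(W)\le C$.
\end{prop}

\begin{proof}
Choose $a\in\mu(W)$ and let $G:=2+\log(4C_0^2)$. For some
$s\in\{0,G,\dots,nG\}$, none of the $n$ numbers $\chi_i(a)$ lies in $(s,s+G]$.
Let
\begin{equation*}
I^+:=\{i\mid\chi_i(a)>s+G\}.
\end{equation*}
By \eqref{eq:triangular}, $V^+$ is $P$-invariant. Lemma~\ref{lem:run} applies to
all sequences in $W^m$, with $h^+=s+G-1$, with $h^0=s+1$, and with some $U\ge1$
depending only on $W$. Notice that $\Theta\le C$, independently of $W$.

Let $E_m$ be the set of words of these sequences, and let $w\in E_m$. The
trajectory with $y_m=0$ and $x_0^+=0$ provides a point $x_m$ with
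\begin{equation*}
|x_m|\le4C_0^2U,\qquad|w(x_m)|\le UC^m.
\end{equation*}
Put $\Omega:=B_{4C_0^2U+1}$. Then $w\Omega\cap B_{UC^m+1}$ contains
\begin{equation*}
w(x_m)+\big(\LL(w)B_1\cap B_1\big).
\end{equation*}
By \eqref{eq:overlap} and \eqref{eq:lower},
\begin{equation*}
\omega(E_m)\le\mathsf m(\Omega)\,(UC^m+1)^n.
\end{equation*}

On the other hand, applying Lemma~\ref{lem:first} to one letter after another
shows that each word comes from at most $C^m$ sequences in $W^m$. So
\eqref{eq:weight} gives $\omega(E_m)\ge C^{-m}\omega(W)^m$. Take $m$-th roots and
let $m\to\infty$. The quantities $U$ and $\mathsf m(\Omega)$, which depend on
$W$, disappear in the limit.
\end{proof}

\begin{cor}\label{cor:cluster}
Suppose $E\subset\G$ is nonempty and $\hmu(E)$ lies in a ball of radius
$\rho\ge1$. Then $E$ contains a cluster of weight at least
$\omega(E)/(C\rho^C)$. In particular $\omega(E)\le C\rho^C$.
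\end{cor}

\begin{proof}
Partition the ball into at most $C\rho^C$ sets of diameter at most $1$.
\end{proof}

\section{Returns to a large ball}\label{sec:returns}

By \eqref{eq:upper}, we must bound the weight of the finite set
\begin{equation*}
\G(R):=\{\gamma\in\G\mid\gamma B_R\cap B_R\ne\emptyset\}.
\end{equation*}
We sort its elements according to which singular values are powers of $R$, and
which are larger or smaller than every such power.

Call $t\in[-\infty,\infty]^n$ a {\em type\/} if it lies in the closure of
\begin{equation*}
\big\{\big(\chi_1(a),\dots,\chi_n(a)\big)\mid a\in\fa^+\big\}.
\end{equation*}
Throughout this section fix a type $t$ with at least one infinite coordinate.
Constants $C$ may now depend on $t$. Define
\begin{equation*}
I^\pm:=\{i\mid t_i=\pm\infty\},\qquad I^0:=\{i\mid t_i\in\R\},\qquad
I^*:=\{i\mid t_i<0\}.
\end{equation*}
Write $x^\pm,x^0,x^*$ for the corresponding components of $x\in V$, and
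$V^\pm,V^0,V^*$ for the coordinate subspaces. By \eqref{eq:triangular},
\begin{equation}\label{eq:monotone}
\text{if $b\in P$ and $b_{ij}\ne0$, then $t_i\ge t_j$.}
\end{equation}
Thus $V^+$ is $P$-invariant, $(bx)^-$ depends only on $x^-$, and $(bx)^*$ depends
only on $x^*$. Set
\begin{equation*}
n_0:=\dim V^0,\qquad T:=\max\big(\{0\}\cup\{|t_i|\mid i\in I^0\}\big).
\end{equation*}
If $a_j\in\fa^+$ is a sequence defining $t$, then any limit of $a_j/|a_j|$ is a
nonzero element of $\fa$ which annihilates $V^0$. Therefore
\begin{equation}\label{eq:nzero}
n_0\le n-\nu.
\end{equation}

For $R>1$, $\ve>0$ and $H\ge1$, let $D(R,\ve,H)$ consist of all
$\gamma\in\G(R)$ such that:
\begin{itemize}
\item $|\chi_i(\mu(\gamma))-t_i\log R|\le\ve\log R$ for $i\in I^0$;
\item $\pm\chi_i(\mu(\gamma))\ge H\log R$ for $i\in I^\pm$.
\end{itemize}

The auxiliary factors will come from clusters of the following kind.

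\begin{defn}
Let $\ve>0$ and $d\ge0$. A cluster $W$ is an {\em $(\ve,d)$-alphabet\/} if, for
some $h\ge1/\ve$:
\begin{itemize}
\item $\pm\chi_i(\mu(\gamma))\ge h$ for $\gamma\in W$ and $i\in I^\pm$;
\item $|\chi_i(\mu(\gamma))|\le\ve h$ for $\gamma\in W$ and $i\in I^0$;
\item $\omega(W)\ge e^{-dh}$.
\end{itemize}
\end{defn}

\noindent
These conditions remain true if $\ve$ or $d$ is increased.

\begin{prop}\label{prop:main}
There exist $\ve_0>0$ and $C_1>0$, depending only on $\G$ and $t$, with the
following property. Let $W$ be an $(\ve,d)$-alphabet with $\ve\le\ve_0$, and let
$R$ be sufficiently large in terms of $W$, $h$ and $\ve$. Let $H\ge1$ and set
\begin{equation*}
D:=D(R,\ve,H),\qquad k:=\Big\lceil\frac{(2T+4)\log R}{h}\Big\rceil.
\end{equation*}
For $m\ge1$, let $E_m$ be the set of words of sequences in
$(W^k\times D\times W^k)^m$. Then
\begin{equation*}
\omega(E_m)\ge\Big(\omega(D)\,R^{-n_0-C_1(\ve+d)}\Big)^m.
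\end{equation*}
\end{prop}

\begin{proof}
Implied constants in $O(\ve)$ depend only on $\G$ and $t$. The letter $c$ denotes
constants which may also depend on $W$, but not on $R$, $H$ or $m$. We take
$\ve_0$ small and then $R$ large, so that in particular $c\le R^\ve$.

Since $h\ge1/\ve$ and $kh\le(2T+5)\log R$, we have
\begin{equation}\label{eq:small}
k\le(2T+5)\,\ve\log R,\qquad C^k\le R^{O(\ve)},\qquad e^{\ve hk}\le R^{O(\ve)}.
\end{equation}
Put $\theta:=C_0e^{-h}$ and $\Theta:=2C_0e^{\ve h}$. For small $\ve_0$ we have
$\theta\le e^{-h/2}\le1/2$ and $\theta\Theta\le1/2$. Hence
\begin{equation}\label{eq:theta}
\theta^k\le R^{-T-2},\qquad\Theta^k\le R^{O(\ve)}.
\end{equation}

A letter coming from $W$ has $|u_j|\le c$. A letter coming from $D$ maps some
point of $B_{CR}$ into $B_R$, so its translational part satisfies
\begin{equation}\label{eq:translation}
|(u_j)_i|\le CR\,\max\big(1,e^{\chi_i(a_j)}\big)\qquad(1\le i\le n).
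\end{equation}

Consider a sequence in $(W^k\times D\times W^k)^m$ with word $w$. Its {\em first
block\/} is
\begin{equation*}
\lambda:=g_1\cdots g_{2k+1},\qquad\hl:=\hg_1\cdots\hg_{2k+1}.
\end{equation*}
By \eqref{eq:product} and \eqref{eq:small},
\begin{equation}\label{eq:block}
\LL(\hl)=\exp(A)\,b,\qquad b\in P,\qquad\|b^{\pm1}\|\le R^{O(\ve)},
\end{equation}
where $\chi_i(A)=(t_i+O(\ve))\log R$ for $i\in I^0$, and $\chi_i(A)\le-\log R$ for
$i\in I^-$. Define
\begin{equation*}
z:=k_0^{-1}w(0),\qquad z':=\hl^{-1}(z).
\end{equation*}
The point $z$ depends only on $w$. The point $z'$ is the corresponding point for
the word $\lambda^{-1}w$ of the remaining $m-1$ blocks, and $z'=0$ if $m=1$.

We shall bound the number of first blocks compatible with a given $w$.

\medskip\noindent
{\em Step 1. We have $|z^*|\le R^{1+O(\ve)}$ and $|z^-|\le c$. The same bounds
hold for $z'$.\/}

Each letter induces an affine map of $V^*$. For a letter from $W$, its linear
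part has norm at most $C_0e^{\ve h}$. For a letter from $D$, its linear part has
norm at most $C_0$, and its translational part is at most $CR$, by
\eqref{eq:translation}. So any product of consecutive letters within one block
induces a map with linear part at most $R^{O(\ve)}$ and translational part at
most $R^{1+O(\ve)}$.

The finitely many $t_i$ with $i\in I^*$ are negative. So by \eqref{eq:block}, for
small $\ve_0$ and large $R$, a whole block contracts $V^*$ by a factor of at least
$2$. Summing a geometric series gives the bound on $z^*$, uniformly in $m$, and
hence also the bound on $(z')^*$.

It follows that the point $\hg_{k+1}\cdots\hg_{2k+1}(z')$ has $V^-$-component at
most $R^{1+O(\ve)}\le R^2$. Each of $\hg_1,\dots,\hg_k$ induces a map of $V^-$
with linear part at most $\theta$ and translational part at most $c$. By
\eqref{eq:theta}, $|z^-|\le\theta^kR^2+2c\le1+2c$. The same bound applies to
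$(z')^-$.

\medskip
Let $\Delta$ be the diagonal map of $V^0$ with entries $R^{t_i}$, and write
$B^0_r:=B_r\cap V^0$.

\medskip\noindent
{\em Step 2. There is a point $p$ with $|p|\le c$ and\/}
\begin{equation*}
\hl(p)\in z^*+\Delta\big(B^0_{R^{1+O(\ve)}}\big).
\end{equation*}

Take the trajectory $x_{2k+1},\dots,x_0$ with $y_{2k+1}=(z')^-$ and $x_0^+=0$, and
let $p:=x_{2k+1}$. Then $\hl(p)=x_0$ and $x_0^-=z^-$. It remains to estimate the
$V^0$-component of $x_0$ and the $V^+$-component of $p$.

By Step~1, $|y_{2k+1}|\le c$. Lemma~\ref{lem:run} applies to the last $k$ letters
of the block, with $h^+=h$ and $h^0=\ve h$. It gives
$|y_{k+1}|\le c\,\Theta^k\le R$. For the remaining letters use the norm
\begin{equation*}
\|y\|_R:=\max_{i\notin I^+}R^{-\max(t_i,0)}|y_i|
\end{equation*}
on $V/V^+$. By \eqref{eq:monotone}, each $b_j$ has operator norm at most $nC_0$
for this norm. The definition of $D$ and \eqref{eq:translation} give
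$\|y_k\|_R\le R^{1+O(\ve)}$. Each of the first $k$ letters multiplies this norm by
at most $nC_0e^{\ve h}$ and adds at most $c$. So by \eqref{eq:small},
\begin{equation}\label{eq:y}
\|y_j\|_R\le R^{1+O(\ve)}\qquad(0\le j\le k).
\end{equation}
The case $j=0$ bounds the coordinates of $x_0$ with $i\in I^0$ and $t_i\ge0$, as
required. For the coordinates with $i\in I^0$ and $t_i<0$, use
\begin{equation*}
x_0-z=\LL(\hl)(p-z').
\end{equation*}
The $V^*$-component of the right side depends only on $(p-z')^*$, which is at
most $R^{1+O(\ve)}$ by Step~1. By \eqref{eq:block},
$|(x_0-z)_i|\le R^{t_i+1+O(\ve)}$, again as required.

Now start from $x_0^+=0$ and apply \eqref{eq:backward}. By \eqref{eq:y}, for
$1\le j\le k$,
\begin{equation*}
|x_j^+|\le\tfrac12|x_{j-1}^+|+R^{T+1+O(\ve)}.
\end{equation*}
For $j=k+1$, the map $\exp(-a_j)$ does not expand $V^+$, and
$|\exp(-a_j)u_j^+|\le CR$ by \eqref{eq:translation}. Hence
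$|x_{k+1}^+|\le R^{T+2}$. Finally Lemma~\ref{lem:run} and \eqref{eq:theta} give
\begin{equation*}
|p^+|\le\theta^kR^{T+2}+c\le1+c.
\end{equation*}

\medskip\noindent
{\em Step 3. For given $w$, the element $\lambda\in\G$ takes at most
$R^{n_0+O(\ve)}$ values.\/}

Let $\Omega:=B_{c+1}$, with $c$ as in Step~2. By \eqref{eq:block}, $\LL(\hl)B_1$
contains $\Delta(B^0_{R^{-O(\ve)}})$. Therefore
$k_0^{-1}\lambda\Omega=\hl\Omega$ contains a translate of
$\Delta(B^0_{R^{-O(\ve)}})$ which lies inside
\begin{equation*}
z^*+\Delta\big(B^0_{R^{1+O(\ve)}}\big).
\end{equation*}
This last set and the frame $k_0$ depend only on $w$. By \eqref{eq:overlap}, each
point is covered by at most $\mathsf m(\Omega)\le R^\ve$ of these translates.
Compare their $n_0$-dimensional volumes; the determinant of $\Delta$ cancels.

\medskip\noindent
{\em Step 4. Counting words.\/}

Fix $w$ and $\lambda$. Since $W$ is a cluster, Lemma~\ref{lem:first} leaves at
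most $C^k$ possibilities for the pairs $(\gamma_j,\beta_j)$ with $j\le k$. By
\eqref{eq:additive}, $\hmu(\gamma_{k+1})$ lies within $Ck$ of
$\hmu(\lambda)-2k\hmu(\gamma)$, for any fixed $\gamma\in W$. This leaves $Ck^C$
possibilities for the next pair. There are at most $C^k$ possibilities for the last
$k$ pairs. Altogether, by Step~3 and \eqref{eq:small}, the first $2k+1$ terms of
the sequence can be chosen in at most $R^{n_0+O(\ve)}$ ways.

Repeat with $\lambda^{-1}w$. We conclude that each $w\in E_m$ comes from at most
$R^{(n_0+O(\ve))m}$ sequences. Summing \eqref{eq:weight} over all sequences,
\begin{equation*}
\omega(E_m)\ge R^{-(n_0+O(\ve))m}\big(\omega(D)\,\omega(W)^{2k}\big)^m.
\end{equation*}
Since $\omega(W)^{2k}\ge e^{-2dhk}\ge R^{-(4T+10)d}$, the proposition follows.
\end{proof}

Proposition~\ref{prop:main} has two uses. It bounds the weight of $D$, and it
turns a poor alphabet into a good one.

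\begin{cor}\label{cor:main}
In the setting of Proposition~\ref{prop:main},
\begin{equation}\label{eq:bound}
\omega(D)\le R^{n_0+C_1(\ve+d)}.
\end{equation}
If furthermore $\omega(D)\ge1$ and $H\ge2$, then there exists an
$(\ve',d')$-alphabet with
\begin{equation}\label{eq:better}
\ve'=\frac{T+1}{H-1},\qquad d'=\frac{n_0+C_1(\ve+d)+1}{H-1}.
\end{equation}
\end{cor}

\begin{proof}
Keep $R$ fixed and assume $D\ne\emptyset$. By \eqref{eq:additive}, $\hmu(E_m)$
lies in a ball whose radius grows linearly in $m$. Corollary~\ref{cor:cluster}
then bounds $\omega(E_m)$ by a polynomial in $m$. Taking $m$-th roots in
Proposition~\ref{prop:main} gives \eqref{eq:bound}.

Now suppose $\omega(D)\ge1$. For large $m$, Corollary~\ref{cor:cluster} provides a
cluster $W'\subset E_m$ with
\begin{equation*}
\omega(W')\ge R^{-(n_0+C_1(\ve+d)+1)m}.
\end{equation*}
By \eqref{eq:additive} and \eqref{eq:small}, after decreasing $\ve_0$ if
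necessary, every $w\in E_m$ satisfies
\begin{align*}
\pm\chi_i(\mu(w))&\ge(H-1)\,m\log R&&(i\in I^\pm),\\
|\chi_i(\mu(w))|&\le(T+1)\,m\log R&&(i\in I^0).
\end{align*}
So $W'$ is an $(\ve',d')$-alphabet, with $h'=(H-1)m\log R$.
\end{proof}

\section{The size of the quotient}\label{sec:conclusion}

\begin{proof}[Conclusion of proof of Theorem~B]
By \eqref{eq:upper} and Lemma~\ref{lem:blichfeldt}, it suffices to show that
$\omega(\G(R))=O(R^{n-\nu+\eta})$ for every $\eta>0$. Suppose on the contrary that
\begin{equation*}
\omega(\G(R_j))\ge R_j^{\,n-\nu+\eta}
\end{equation*}
for some $\eta>0$ and some sequence $R_j\to\infty$.

Normalize $\omega$ to a probability measure on $\G(R_j)$, and push it forward to
the compact space $[-\infty,\infty]^n$ by
\begin{equation*}
\gamma\longmapsto\Big(\frac{\chi_i(\mu(\gamma))}{\log R_j}\Big)_{1\le i\le n}.
\end{equation*}
Pass to a weakly convergent subsequence, and let $t$ be a point in the support of
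the limit. Then $t$ is a type. Every neighborhood of $t$ has mass bounded away from
zero for large $j$. So for all $\ve>0$ and $H\ge1$,
\begin{equation}\label{eq:heavy}
\omega\big(D(R_j,\ve,H)\big)\ge R_j^{\,n-\nu+\eta/2}\qquad\text{for large $j$.}
\end{equation}
(The definition of $D(R,\ve,H)$ makes sense for every type.)

Suppose first that all coordinates of $t$ are finite. Every $\gamma\in D(R,1,1)$
satisfies $|\mu(\gamma)|\le C\log R$ and $|f(\gamma)|\le2R$. So $D(R,1,1)$ is a
union of at most $C(\log R)^{\dim\fa}R^{\dim V_S}$ clusters.
Proposition~\ref{prop:cluster} and \eqref{eq:fixed} now contradict
\eqref{eq:heavy}.

Thus $t$ has an infinite coordinate, and \S\ref{sec:returns} applies. We use
\eqref{eq:heavy} three times.

First take $H\ge(T+1)/\ve_0$, and choose $\gamma\in D(R_j,1,H)$ for some large
$j$. Then $\{\gamma\}$ is an $(\ve_0,d_0)$-alphabet, with $h=H\log R_j$ and
$d_0=\ell(\mu(\gamma))/h$. Fix this alphabet.

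Next let $0<\ve\le\ve_0$. Apply Corollary~\ref{cor:main} to the fixed alphabet and
to $D(R_j,\ve_0,H)$, taking $H$ large and then $j$ large. The numbers in
\eqref{eq:better} tend to $0$ as $H\to\infty$, so we obtain an
$(\ve,\ve)$-alphabet.

Finally apply \eqref{eq:bound} to this new alphabet. By \eqref{eq:nzero},
\begin{equation*}
\omega\big(D(R_j,\ve,1)\big)\le R_j^{\,n-\nu+2C_1\ve}\qquad\text{for large $j$.}
\end{equation*}
When $2C_1\ve<\eta/2$, this contradicts \eqref{eq:heavy}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Lemma~\ref{lem:blichfeldt}, it suffices to prove $J(R)=O(R^{2n-2+\ve})$ for all
$\ve>0$. We induct on $n$. If $\G$ contains a nontrivial translation, apply
Lemma~\ref{lem:translations} and the inductive hypothesis. Suppose it does not. If
$\LL(\G)$ were bounded, then $\G$ would be a discrete group of Euclidean
isometries, and hence virtually abelian by Bieberbach's theorem. So Theorem~B
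applies. A nonzero diagonalizable endomorphism of trace zero has rank at least
two, so $\nu\ge2$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The holonomy group $\G$ of a complete flat Lorentz manifold is unimodular. If
every $\LL(\G)$-invariant subspace is nondegenerate, then orthogonal complements
show that $\G$ is reductive. In that case Theorem~A applies. Otherwise $\LL(\G)$
preserves a null line. The Lorentz isometries whose linear parts preserve this
line form an amenable Lie group with finitely many components. Discrete subgroups
of such a group are virtually polycyclic \cite[\S2]{Mi}.
\end{proof}

\appendix
\section*{Appendix. Proof of Lemma~\ref{lem:discrete}}

We use the following theorem of Auslander \cite[Theorem~8.24]{Ra}. If $\G$ is a
discrete subgroup of a Lie group $G$, and $Q\subset G$ is a closed connected
solvable normal subgroup, then the closure of the image of $\G$ in $G/Q$ has
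solvable identity component.

Let $S_c$ be the identity component of the center of $S$. Apply the theorem to
$G=S\ltimes V$ and $Q=S_c\ltimes V$. The Lie algebra of the closure is a solvable
subalgebra of the semisimple Lie algebra of $S/S_c$. It is normalized by
$\LL(\G)$, so it is an ideal by Zariski density, and therefore it is zero. Thus
$\G$ has discrete image in $S/S_c$.

Let $\G_c$ be the kernel of $\G\to S/S_c$. A commutator of an element of $\G_c$
with an element of $\G$ is a translation, and is therefore trivial. So $\G_c$ is
central. Let $V_1$ be the space of vectors fixed by $\LL(\G_c)$, and $V_2$ its
orthogonal complement. Both are $S$-invariant, so $\G$ acts affinely on each
factor of $V=V_1\oplus V_2$.

The group $\G_c$ fixes a point $x_2\in V_2$. Indeed, if $V_2\ne0$, choose
$\gamma\in\G_c$ whose linear part is nontrivial on $V_2$. This linear part is
semisimple, so $V_2$ is the direct sum of the image and the kernel of
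$1-\LL(\gamma)$. On the first summand $\gamma$ has a unique fixed point, which all
of $\G_c$ must fix. Continue with the second summand.

On $V_1$, an element $\gamma\in\G_c$ acts by a translation. Since $\gamma$ is
central, the translation vector is fixed by $\LL(\G)$, and hence equals
$f(\gamma)$. So $\gamma(x_2)=x_2+f(\gamma)$. By properness, only finitely many
$\gamma\in\G_c$ have $f(\gamma)$ in a given bounded set.

Now suppose $(\LL(\gamma),f(\gamma))$ lies in a given compact set. Then $\gamma$
lies in one of finitely many cosets $\gamma_i\G_c$, and $f(\gamma_i^{-1}\gamma)$
is bounded. This leaves finitely many possibilities for $\gamma$. \qed

\end{document}
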